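# Typical dispersing billiards have subexponential complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bálint and Tóth proved exponential mixing for finite-horizon dispersing billiards in dimension $d\ge3$, assuming that the complexity of the singularities grows subexponentially. According to the most recent account, no table was known to satisfy this assumption. We verify it for periodic Lorentz gases with well-separated balls and a long period, whenever the radii or the centres are algebraically independent. This yields an explicit example in dimension three. The proof adapts the incremental Lyapunov and dwell-time argument of Girard, Pola and Tabuada. We also prove that generic smooth tables have bounded complexity in every dimension, as Bálint and Tóth conjectured.

## 1. Introduction

Fix $d\ge2$ and a lattice $\Lambda\subset\mathbb R^d$. A *table* consists of convex bodies $O_1,\dots,O_m$ with $C^3$ boundaries of positive curvature, whose $\Lambda$-translates (the *scatterers*) are pairwise disjoint. We always assume *finite horizon*: every line meets the interior of a scatterer. Let $g>0$ be the least distance between two scatterers, and let $T$ be the collision map on $\mathbb R^d/\Lambda$.

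The map $T$ is singular at grazing collisions. The singularities of $T^n$ cut phase space into pieces, which we count by their collision sequences, that is, by the next $n$ scatterers hit in $\mathbb R^d$. The *complexity* $K(n)$ is the largest number of pieces that accumulate at one phase point.

### Previous results

For $d=2$, Bunimovich showed that $K(n)=O(n)$ (see [CM]), and Young [Y] proved exponential mixing. For $d\ge3$, the known result on exponential mixing is conditional.

**Theorem (Bálint–Tóth [BT1]).** *If $K(n)=e^{o(n)}$, then $T$, with its smooth invariant measure, has exponential decay of correlations for Hölder observables.*

The hypothesis can fail [BT2]. Bálint and Tóth conjectured that $K(n)$ is bounded for typical tables ([BT1, Conjecture 3.3], restated in [DK, Conjecture 2.2]).

Dimension counting predicts at most $2d-2$ grazing collisions on each trajectory. This bound is stated for generic scatterers, with a perturbation argument, in a 2005 preprint of Batchourine [B]. The later literature nevertheless treats it as unproved, even for $d=2$ [DK]. In the plane, generic tables are known to have no grazing *periodic* orbit [FL].

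In December 2026, Nándori and Tóth [NT, §1.2] considered the weaker requirement that complexity grow more slowly than the expansion rate. They report that, for $d\ge3$, there is no proof for typical tables, no specific example, and no proof that a single such table exists.

### Results

A *Lorentz gas* is a table of balls, with centres $c_1,\dots,c_m$ and radii $r_1,\dots,r_m$. Put $R=\max r_j$. Call the gas *sparse* if:

- **(S1)** $g>2R$.
- **(S2)** There are $H,\delta>0$ such that every segment of length $H$ contains a point at depth at least $\delta$ inside some ball, and every nonzero vector of $\Lambda$ is longer than $H(H/\delta+1)+2R$.

These conditions are open. By compactness, every finite-horizon gas satisfies (S2) once $\Lambda$ is replaced by a large integer multiple of itself. Henk and Zong [HZ] constructed, for all $d$ and $\varepsilon>0$, periodic packings of unit balls whose concentric balls of radius $\varepsilon$ have finite horizon. So sparse gases exist in every dimension.

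**Theorem 1.** *Suppose a sparse Lorentz gas satisfies one of the following.*

*(a) The radii are algebraically independent over the field generated by the coordinates of the centres and of $\Lambda$.*

*(b) The $md$ coordinates of the centres are algebraically independent over the field generated by the radii and the coordinates of $\Lambda$.*

*Then any $n$ consecutive collisions include only $o(n)$ grazing ones, uniformly over all trajectories, and $K(n)=e^{o(n)}$.*

Thus the exceptional sparse gases lie in countably many algebraic hypersurfaces. Case (b) allows identical balls. Section 5 gives an explicit example.

For general shapes, fix $3\le r\le\infty$ and identify a table with its support functions. The $C^r$ tables form an open set $\mathcal T\subset C^r(S^{d-1})^m$.

**Theorem 2.** *For a dense $G_\delta$ set of tables in $\mathcal T$, every trajectory has at most $2d-2$ grazing collisions, and $K(n)\le 4^{d-1}$ for all $n$. The same holds almost surely for any random table whose support functions have independent spherical-harmonic coefficients, each with a density.*

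Theorem 2 proves the conjecture in its topological form and in a probabilistic form. The constant is the one in [B]. The contribution here is a complete proof, including trajectories that revisit boundary points, for which collisions cannot be perturbed independently.

Combining these theorems with [BT1] gives the following.

**Corollary 3.** *The tables in Theorems 1 and 2 have exponential decay of correlations. In particular, exponentially mixing Lorentz gases exist in every dimension, and exponential mixing is generic among finite-horizon dispersing billiards.*

### Method

Girard, Pola and Tabuada [GPT, §4] compare two trajectories with the same switching sequence through an incremental Lyapunov function. Their basic estimate has the form
$$V_{\rm next}\le\lambda V+\text{error},\qquad \lambda<1.$$
It makes a sublevel set of $V$ invariant, so errors never accumulate. A dwell time ensures that the contraction between switches pays for the loss at each switch.

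Here the switching sequence is the sequence of balls hit, and the error comes from varying one ball. The dwell time becomes the amount of turning between two visits to that ball. We obtain their estimate in reversed time, and show that a variation which preserves a grazing collision is pushed out of the invariant sublevel set. This produces a strictly increasing quadratic form, which Poincaré recurrence forbids.

The form $dq\cdot dv$ that we use is classical [LW]. Algebraic genericity of billiard parameters was used by Simányi and Szász [SS]. Combining algebraic relations with recurrence is in the spirit of density-zero results on the dynamical Mordell–Lang problem [BGT]. Theorem 2 has a separate proof, by counting transcendence degrees.

## 2. Grazing collisions control complexity

A *path* is a bi-infinite sequence of boundary points $q_k$, called *contacts*, with outward unit normals $\nu_k$ and unit velocities $v_k$, such that
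$$q_{k+1}=q_k+\tau_kv_k,\qquad v_k-v_{k-1}=s_k\nu_k,\qquad s_k=2v_k\cdot\nu_k\in[0,2].\tag{1}$$
We require that $\tau_k\ge g$ and that the segments avoid the interiors of the scatterers. A contact is *grazing* if $s_k=0$, and is a *reflection* otherwise.

A path may omit some grazing contacts of the underlying trajectory. With this convention, limits of paths are paths. Finite horizon gives a bound $\tau_k\le\tau_{\max}$. Hence the space $\Omega$ of paths modulo $\Lambda$ is compact, and the shift is a homeomorphism of it.

Let $t(n)$ be the largest number of grazing contacts among $n$ consecutive contacts of a path. The bounds $g$ and $\tau_{\max}$ are locally uniform in the table. Taking limits of paths therefore shows that $t(n)$ is an upper semicontinuous function of the table.

**Lemma 4.** *With $C=\lceil\tau_{\max}/g\rceil$, we have $K(n)\le2^{t(Cn)}$.*

*Proof.* Suppose phase points with a common collision sequence of length $n$ converge to $x$. Along a subsequence, their contacts converge to those of a path starting at $x$. This path is the trajectory of $x$ with some grazing contacts omitted.

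Its next $n$ contacts occur within time $n\tau_{\max}$, so they are among the next $Cn$ contacts of the full trajectory. The collision sequence is therefore determined by which of at most $t(Cn)$ grazing contacts are omitted. ∎

## 3. The incremental Lyapunov function

In Sections 3 and 4 the table is a sparse Lorentz gas. A contact has *class* $j$ if it lies on a translate of the $j$-th ball.

**Lemma 5 (dwell condition).** *If contacts $a<b$ have the same class, then $\sum_{a<k<b}s_k\ge1$.*

*Proof.* Note that $s_k=|v_k-v_{k-1}|$. Suppose first that the two contacts lie on the same ball, so that $b\ge a+2$. If the sum is less than $1$, then $v_k\cdot v_a>1/2$ for $a\le k<b$. Hence $|q_b-q_a|>g>2R$, which is impossible.

Otherwise, by (S2), the path between them contains $\lceil H/\delta\rceil$ consecutive pieces of length $H$. Consider one piece, and let $\sigma$ be the sum of the $s_k$ in its interior. At each time, the piece is within $H\sigma$ of the straight motion with the same initial position and velocity. That motion reaches depth $\delta$ in a ball, so $H\sigma\ge\delta$. Summing over the pieces proves the claim. ∎

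### Variations

A *derivation* is a $\mathbb Q$-linear map $D:\mathbb R\to\mathbb R$ with $D(xy)=xDy+yDx$. It acts on vectors coordinatewise. We use two standard facts [L, Ch. VIII, §5].

- **(D1)** Given $z,\zeta\in\mathbb R^M$, there is a derivation with $Dz=\zeta$ if and only if $\nabla P(z)\cdot\zeta=0$ for every rational polynomial $P$ vanishing at $z$.
- **(D2)** A derivation that vanishes on a field vanishes on every real number algebraic over that field.

A derivation is thus an infinitesimal variation preserving all algebraic relations. In particular, it preserves every grazing collision at once.

Fix a class $j$ and a number $\kappa\in(0,1)$ with $\kappa^2g\ge2R$. In case (b), also fix a unit vector $e$. Call $D$ *admissible* if, for some real number $\rho=\rho(D)$,
$$Dr_j=\rho\quad\text{in case (a)},\qquad Dc_j=\rho e\quad\text{in case (b)},$$
and $D$ annihilates all other radii, centres and lattice coordinates.

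Admissible derivations form a real vector space. By algebraic independence, the linear functional $\rho$ is not identically zero on it.

Call a contact $k$ *marked* if it is grazing and of class $j$, and if in case (b) it also satisfies $e\cdot\nu_k\ge\kappa$.

Fix a path and an admissible $D$, and put
$$x_k=Dq_k,\qquad w_k=Dv_k,\qquad Q_k=x_k\cdot w_k.$$
Let $F$ be the field of real numbers algebraic over the field generated by the table parameters, $q_0$ and $v_0$. Each contact is obtained from a neighbouring one by solving a quadratic equation. So $F$ contains all coordinates of the path, and it is unchanged if $(q_0,v_0)$ is replaced by $(q_k,v_k)$.

**Proposition 6.** *If contacts $0$ and $n>0$ are marked, and $D$ is admissible and nonzero on $F$, then $Q_n>Q_0$.*

*Proof.* Write $r_{(k)}$ for the radius at contact $k$. Then
$$x_k=f_k+r_{(k)}D\nu_k,$$
where $f_k=0$ unless $k$ has class $j$. At contacts of class $j$, we have $f_k=\rho\nu_k$ in case (a) and $f_k=\rho e$ in case (b).

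Applying $D$ to (1) and to $|v_k|^2=|\nu_k|^2=1$ gives $w_k\perp v_k$, $D\nu_k\perp\nu_k$, and
$$x_{k+1}=x_k+\tau_kw_k+(D\tau_k)v_k,\qquad w_k-w_{k-1}=(Ds_k)\nu_k+s_kD\nu_k.$$
Define the Lyapunov function at the middle of a flight by
$$V_k=x_k\cdot w_k+\tfrac12\tau_k|w_k|^2=x_{k+1}\cdot w_k-\tfrac12\tau_k|w_k|^2.$$
Subtracting gives
$$V_k-V_{k-1}=\tfrac12\tau_{k-1}|w_{k-1}|^2+\tfrac12\tau_k|w_k|^2+r_{(k)}s_k|D\nu_k|^2+f_k\cdot(w_k-w_{k-1}).\tag{2}$$
Contact $n$ is grazing, so $w_n=w_{n-1}$. Therefore
$$V_0=Q_0+\tfrac12\tau_0|w_0|^2,\qquad Q_n=V_{n-1}+\tfrac12\tau_{n-1}|w_{n-1}|^2.\tag{3}$$

*Step 1: the case $\rho=0$.* By (2) and (3),
$$Q_n-Q_0=\sum_{0\le k<n}\tau_k|w_k|^2+\sum_{0<k<n}r_{(k)}s_k|D\nu_k|^2.$$
By Lemma 5, some $0<k<n$ has $s_k>0$. If the right side vanishes, then $x_k=w_k=0$ for this $k$, and $D$ vanishes on $F$ by (D2). So $Q_n>Q_0$.

From now on assume $\rho\ne0$, and put $\eta=\rho^2/g>0$.

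*Step 2: one-step estimates.* We have $\frac g2|w|^2-|\rho||w|\ge-\eta/2$ for every $w$. So at a contact of class $j$, (2) gives
$$V_k\ge V_{k-1}-\eta.\tag{4}$$
At any other contact $x_k=r_{(k)}D\nu_k$, and (S1) gives
$$V_k-V_{k-1}\ge R|w_{k-1}|^2+\frac{s_k}{R}|x_k|^2.\tag{5}$$
The right side is at least $2\sqrt{s_k}\,|x_k||w_{k-1}|\ge s_k|x_k||w_{k-1}|$. Also $V_{k-1}\le|x_k||w_{k-1}|$. Hence at such a contact
$$V_k\ge(1+s_k)V_{k-1}.\tag{6}$$

Let $0=k_0<k_1<\dots<k_l=n$ be the contacts of class $j$ in $[0,n]$. For $i\ge1$ put $U_i=V_{k_i-1}$.

*Step 3: if $Q_0\ge0$, then $U_1\ge Q_0+2\eta$.* By (3) and (5), $V_k\ge0$ for $0\le k<k_1$. Let $\xi_k^+$ and $\xi_k^-$ be the components of $x_k$ orthogonal to $v_k$ and to $v_{k-1}$, respectively. Along a flight, $\xi_{k+1}^-=\xi_k^++\tau_kw_k$, so
$$|\xi_{k+1}^-|^2=|\xi_k^+|^2+2\tau_kV_k.$$
For $0<k<k_1$ we have $x_k\perp\nu_k$. Hence $x_k\cdot v_k=x_k\cdot v_{k-1}$, and $|\xi_k^+|=|\xi_k^-|$.

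Since contact $0$ is marked, $\nu_0\perp v_0$ and
$$|\xi_0^+|\ge|x_0\cdot\nu_0|=|f_0\cdot\nu_0|\ge\kappa|\rho|.$$
It follows that $|x_k|\ge\kappa|\rho|$ for $0<k<k_1$. Summing (5) and using Lemma 5,
$$U_1\ge Q_0+\kappa^2\rho^2/R\ge Q_0+2\eta.$$

*Step 4: errors do not accumulate.* Suppose $1\le i<l$ and $U_i\ge2\eta$. By Lemma 5, $\prod_{k_i<k<k_{i+1}}(1+s_k)\ge2$. So (4) and (6) give $U_{i+1}\ge2(U_i-\eta)$, that is,
$$U_i\le\tfrac12U_{i+1}+\eta.$$
This is the estimate of [GPT] in reversed time. Since $U_i\ge2\eta$, it implies $U_{i+1}\ge U_i$.

*Conclusion.* If $Q_0\ge0$, then Steps 3 and 4 and (3) give $Q_n\ge U_l\ge Q_0+2\eta$. If $Q_n\le0$, apply this to the reversed path, on which $Q$ changes sign at the two marked contacts. We get $-Q_0\ge-Q_n+2\eta$. In the remaining case, $Q_0<0<Q_n$. ∎

## 4. Proof of Theorem 1

By Lemma 4 it suffices to show that $t(n)=o(n)$. Suppose not.

Take the empirical measures on $\Omega$ of longer and longer blocks whose proportion of grazing contacts is bounded below. A weak limit $\mu$ is shift invariant. It gives positive mass to $\{s_0=0\}$, because this set is closed.

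There are finitely many classes, and finitely many caps $\{\nu:e\cdot\nu\ge\kappa\}$ cover the unit sphere. So we can choose $j$, and $e$ in case (b), such that
$$G=\{\omega\in\Omega:\text{contact }0\text{ is marked}\}$$
has positive measure. The first-return map $S$ of $G$ is defined almost everywhere and preserves $\mu|_G$.

For $\omega\in G$, let $W(\omega)$ be the space of restrictions to $F=F(\omega)$ of admissible derivations. By (D2), the map $D\mapsto(\rho,Dq_0,Dv_0)$ embeds $W(\omega)$ in $\mathbb R^{2d+1}$. The subspace $E(\omega)=\ker\rho$ has codimension one.

Write $Q_\omega$ for the quadratic form $Dq_0\cdot Dv_0$ on $W(\omega)$. Since $F(S\omega)=F(\omega)$, the spaces $W$ and $E$ and the functional $\rho$ are the same for $\omega$ and $S\omega$. Proposition 6 says that
$$Q_{S\omega}-Q_\omega\ \text{ is positive definite on }W(\omega).\tag{7}$$

For a quadratic form, let $\operatorname{ind}$ denote the largest dimension of a subspace on which it is positive definite. Define
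$$I(\omega)=\operatorname{ind}\big(Q_\omega|_{E(\omega)}\big),\qquad J_a(\omega)=\operatorname{ind}\big(Q_\omega-a\rho^2\big)\quad(a\in\mathbb Q).$$

These bounded functions are Borel. Indeed, by (D1), the image of $W(\omega)$ in $\mathbb R^{2d+1}$ is cut out by countably many linear equations whose coefficients are Borel functions of $\omega$. By Gram–Schmidt, the orthogonal projection onto it is Borel. The same holds for $E(\omega)$.

By (7), $I\circ S\ge I$ and $J_a\circ S\ge J_a$. Since $S$ preserves a finite measure, equality holds almost everywhere. Fix $\omega$ with
$$I(S\omega)=I(\omega),\qquad J_a(S\omega)=J_a(\omega)\quad\text{for all }a\in\mathbb Q.\tag{8}$$

The form $Q_\omega|_E$ is nondegenerate. Otherwise it would be nonnegative on a subspace of dimension $I(\omega)+1$, and (7) would give $I(S\omega)>I(\omega)$.

Hence there is $D_*\in W$ that is $Q_\omega$-orthogonal to $E$ and has $\rho(D_*)=1$. Put $a_*=Q_\omega(D_*)$. For $D\in E$ and $y\in\mathbb R$,
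$$(Q_\omega-a\rho^2)(D+yD_*)=Q_\omega(D)+(a_*-a)y^2.$$
Thus $J_a(\omega)=I(\omega)$ for all rational $a>a_*$.

The same formula shows that $Q_\omega-a_*\rho^2$ is nonnegative on a subspace of dimension $I(\omega)+1$. By (7), $Q_{S\omega}-a_*\rho^2$ is positive definite on this subspace. It stays so when $a_*$ is replaced by a slightly larger rational $a$. Then
$$J_a(S\omega)\ge I(\omega)+1>J_a(\omega),$$
contradicting (8). ∎

## 5. An explicit example in dimension three

List the vectors $u\in\mathbb Z^3$ with $0<|u|<4$ in lexicographic order. Assign to them the successive primes $p_u\equiv3\pmod4$, starting from $7$. For each $u$, let $i$ be the first index with $u_i\ne0$, and put
$$\phi_u(z)=z_i+\sum_{l\ne i}(u_iz_l-u_lz_i)^2,\qquad A_u=u_i\cdot\{0,2,4,\dots,p_u-3\}\subset\mathbb F_{p_u}.$$
Define
$$X=\{z\in\mathbb Z^3:\ \phi_u(z)\bmod p_u\in A_u\text{ for every }u\},$$
$$N=\prod_up_u,\qquad H=5000N^3,\qquad L=21H^2.$$

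Take $\Lambda=L\mathbb Z^3$, which preserves $X$. Let $c_1,\dots,c_m$ be the points of $X\cap[0,L)^3$ in lexicographic order. With $\pi_j$ the $j$-th prime, put
$$r_j=1-\tfrac1{20}\exp(-\sqrt{\pi_j}).$$

**Proposition 7.** *This is a sparse Lorentz gas satisfying (a). It therefore has subexponential complexity and mixes exponentially.*

*Proof.* The numbers $\sqrt{\pi_j}$ are linearly independent over $\mathbb Q$. So (a) follows from the Lindemann–Weierstrass theorem.

*Separation.* We have $\phi_u(z+u)=\phi_u(z)+u_i$ and $A_u\cap(A_u+u_i)=\emptyset$. So points of $X$ are at distance at least $4$ from each other. Since $R<1$, (S1) holds.

*Progressions.* We claim that, for every $z\in\mathbb Z^3$ and every primitive $b\in\mathbb Z^3$, some point $z+kb$ with $0\le k<N$ lies in $X$. By the Chinese remainder theorem, it suffices to show that each polynomial $k\mapsto\phi_u(z+kb)$ takes a value in $A_u$ modulo $p=p_u$.

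Its quadratic coefficient is a sum of two squares, and $p\equiv3\pmod 4$. If this coefficient vanishes modulo $p$, then $b$ is a nonzero multiple of $u$ modulo $p$. The polynomial is then linear with slope $b_i\ne0$, so it takes every value.

Otherwise, the omitted values form a translate of the set of nonzero squares or of the set of nonsquares. This set has $(p-1)/2$ elements, and each nonzero difference occurs in it $(p-3)/4$ times (it is a Paley difference set). The set $A_u$ has the same size, but the difference $2u_i$ occurs in it at least $(p-3)/2$ times. So $A_u$ contains a value that is not omitted, proving the claim.

*Horizon.* Consider a ray from $x$ with unit direction $v$, and put $M=50N$. Apply Dirichlet's simultaneous approximation theorem to the ratios of the coordinates of $v$ to its largest coordinate in absolute value, and divide by a greatest common divisor. This gives a primitive $b\in\mathbb Z^3$ and $0<a\le\sqrt3M^2$ with $|b-av|\le\sqrt2/M$.

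Let $z$ be an integer point nearest to $x$, and choose $0\le k<N$ with $z+kb\in X$. Then $ka<H$ and
$$|z+kb-(x+kav)|\le\frac{\sqrt3}2+\frac{\sqrt2}{50}<0.9.$$
All radii exceed $0.95$, so we may take $\delta=1/20$. Finally $L>20H^2+H+2$, which gives (S2). ∎

## 6. Proof of Theorem 2

Let $\Bbbk$ be the countable field generated by the coordinates of $\Lambda$. All transcendence degrees below are over $\Bbbk$.

Call a table *$N$-generic* if any $\ell\le N$ boundary points $y_1,\dots,y_\ell$ that are distinct modulo $\Lambda$, with normals $\nu_1,\dots,\nu_\ell$, satisfy
$$\operatorname{trdeg}(y_1,\nu_1,\dots,y_\ell,\nu_\ell)\ge d\ell.\tag{9}$$
Let $\mathcal P_N$ be the space of $m$-tuples of polynomials of degree at most $2N$, restricted to $S^{d-1}$.

**Lemma 8.** *Let $h\in C^r(S^{d-1})^m$. For almost every $p\in\mathcal P_N$ with $h+p\in\mathcal T$, the table $h+p$ is $N$-generic.*

*Proof.* After translating by $\Lambda$, assume $y_i\in\partial O_{j_i}$. Fix $\ell$ and the labels $j_i$. The pairs $(j_i,\nu_i)$ are distinct, and
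$$y_i=(h+p)_{j_i}(\nu_i)\,\nu_i+\nabla(h+p)_{j_i}(\nu_i),\qquad1\le i\le\ell,\tag{10}$$
where $\nabla$ is the gradient on the sphere.

These are $d\ell$ affine equations in $p$, and they have full rank. Indeed, consider an affine function of $z$ multiplied by $\prod|z-\nu_{i'}|^2$, where $i'\ne i$ runs over the indices with $j_{i'}=j_i$. It can have any value and gradient at $\nu_i$, while both vanish at these $\nu_{i'}$.

A tuple violating (9) lies in an algebraic subset of $(\mathbb R^d\times S^{d-1})^\ell$ that is defined over $\Bbbk$ and has dimension less than $d\ell$. There are countably many such sets. Each is a finite union of smooth manifolds $Z$ of dimension less than $d\ell$.

Restrict $Z$ to the open part where the pairs $(j_i,\nu_i)$ are distinct. By full rank, the solutions of (10) in $Z\times\mathcal P_N$ form a $C^1$ manifold of dimension less than $\dim\mathcal P_N$. Its projection to $\mathcal P_N$ has measure zero. ∎

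**Proposition 9.** *An $N$-generic table has $t(N)\le2d-2$.*

*Proof.* Consider contacts $1,\dots,N$ of a path. Call $[a,b]\subset[1,N]$ a *loop* if $a<b$ and $q_b-q_a\in\Lambda$.

*Step 1: every loop has a reflection strictly inside it.* Otherwise the path from $q_a$ to $q_b$ is straight. Its translates by multiples of $q_b-q_a$ form a line avoiding the interiors of all scatterers. This contradicts finite horizon.

*Step 2: if $[a,b]$ contains no loop, it has at most $2d-2$ grazing contacts.* Let it have $\ell$ contacts, of which $\gamma$ are grazing. Adjoin their data to $\Bbbk$ in time order.

- The pair $(q_a,v_{a-1})$ adds at most $2d-1$ to the transcendence degree.
- Each later position $q_k$ adds at most $1$, for the flight time.
- Each normal $\nu_k$ adds at most $d-1$. At a grazing contact it adds at most $d-2$, because $\nu_k\perp v_{k-1}$.
- Each $v_k$ is determined by $v_{k-1}$ and $\nu_k$.

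The total is at most $d\ell+2d-2-\gamma$. So (9) gives $\gamma\le2d-2$.

*Step 3: if, in addition, $[c,b+1]$ is a loop for some $c\in[a,b]$, then $\gamma\le d-1$.* Let $i$ be the last reflection in $(c,b]$, which exists by Step 1. Then $v_i$ points from $q_i$ to a lattice translate of $q_c$. Hence
$$\nu_i=\frac{v_i-v_{i-1}}{|v_i-v_{i-1}|}$$
is algebraic over the data adjoined before it. This lowers the total in Step 2 by $d-1$.

*Step 4: if $[a,a']$ and $[b',b]$ are loops with $a'\le b'$, then $[a',b']$ has no grazing contact.* Let $\alpha$ and $\beta$ be the first and last reflections in $(a,b)$. By Step 1, $\alpha<a'\le b'<\beta$.

Working modulo $\Lambda$, let $P$ be the set of reflection points in $[\alpha,\beta]$. Let $P'$ be the set of contact points in $[\alpha,\beta]$ that are not in $P$. Choose representatives in $\mathbb R^d$. Both $q_a$ and $q_b$ are congruent to points of $P\cup P'$.

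Each point of $P'$ lies on a segment joining lattice translates of points of $P$, and its normal is orthogonal to that segment. So the point and its normal add at most $1+(d-2)$ to the transcendence degree of $\Bbbk(P)$.

The normal at a reflection in $[\alpha,\beta]$ is algebraic over its position and the positions of the two neighbouring reflections. At the two ends we use $q_a$ and $q_b$ as the neighbours. So the normals at points of $P$ are algebraic over $\Bbbk(P,P')$. Now (9) gives
$$d|P|+d|P'|\le\operatorname{trdeg}(P)+(d-1)|P'|.$$
Therefore $P'$ is empty, and the $d|P|$ coordinates of $P$ are algebraically independent.

A grazing contact in $[\alpha,\beta]$ is collinear with its two neighbouring reflections. By Step 1, these three points are distinct modulo $\Lambda$. They are thus lattice translates of three different points of $P$. Their collinearity is a nontrivial polynomial relation over $\Bbbk$, which is a contradiction.

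*Conclusion.* If $[1,N]$ contains no loop, apply Step 2. Otherwise let $k$ be the smallest right endpoint of a loop, and let $l$ be the largest left endpoint.

By Step 3 and its time reversal, each of $[1,k-1]$ and $[l+1,N]$ has at most $d-1$ grazing contacts. If $l<k$, these intervals cover $[1,N]$. If $k\le l$, Step 4 shows that $[k,l]$ has no grazing contact. ∎

The set $\mathcal T_N$ of tables with $t(N)\le2d-2$ is open, by upper semicontinuity. It is dense by Lemma 8 and Proposition 9. By Baire's theorem, $\bigcap_N\mathcal T_N$ is a dense $G_\delta$. On this set, Lemma 4 gives $K(n)\le2^{2d-2}$.

For the random table, condition on all coefficients of degree greater than $2N$. The remaining coefficients have a density on $\mathcal P_N$. By Lemma 8 and Proposition 9, the table lies in $\mathcal T_N$ almost surely. Intersecting over $N$ proves Theorem 2. ∎

## 7. A planar consequence and the limits of the results

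For $d=2$, let $h>0$ be the topological entropy. Let $\sigma$ bound the proportion of collisions within some fixed angle of grazing, over all orbit blocks of some fixed length. Demers and Korepanov [DK, Theorem 2.1] prove that, if $h>\sigma\log4$, the measure of maximal entropy has Hölder correlations
$$O\big(n^{-h/(\sigma\log2)+2+\varepsilon}\big)$$
for every small $\varepsilon>0$.

By compactness of $\Omega$, for each $N$ there is an angle for which any $\sigma\ge t(N)/N$ is such a bound. Hence, for the planar tables of Theorems 1 and 2, the measure of maximal entropy mixes faster than every power. In [DK] this conclusion was conditional on the Bálint–Tóth conjecture.

Within the finite-dimensional family of Lorentz gases, two questions remain open: whether sparseness can be dropped, and whether typical complexity is bounded rather than only subexponential. All mixing statements here concern the collision map, not the flow.
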